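\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Sym}{\mathcal{S}^n}
\newcommand{\uE}{\underline{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Energy inequalities for arbitrary initial data]
{The strong and the local energy inequality for the Euler equations
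with arbitrary initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every divergence--free $L^2$ initial velocity on $\R^n$ or $\T^n$,
$n\geq 2$, we construct a global weak solution of the incompressible Euler
equations whose energy is nonincreasing at all times and which satisfies the
local energy inequality wherever the latter makes sense, that is, wherever the
velocity is locally in $L^3$. This proviso cannot be dropped: for some data the
only admissible solution is not in $L^3_{loc}$.

The proof rests on an alternative. Before uniqueness is lost, the admissible
solution conserves the energy, and it does so locally wherever it is in $L^3$.
As soon as uniqueness is lost, there are infinitely many locally bounded
continuations satisfying the local energy equality.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq 2$ and let $\D$ be either $\R^n$ or the torus $\T^n=\R^n/\Z^n$. The
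subject of this note is the initial value problem
\begin{equation}\label{e:euler}
\left\{\begin{array}{l}
\partial_t v+\dv (v\otimes v)+\nabla p=0,\\
\dv v=0,\\
v(\cdot,0)=v^0,
\end{array}\right.
\end{equation}
where $v^0$ is an arbitrary element of the space $H$ of divergence--free fields
in $L^2(\D;\R^n)$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the
norm and the scalar product of $L^2(\D)$, $H_w$ for $H$ with its weak topology,
and $\V$ for the dense subspace of smooth compactly supported fields in $H$. By
a \emph{weak solution} we mean a map $v\in C([0,\infty[;H_w)$ such that
\begin{equation}\label{e:weak}
\langle v(t)-v^0,\varphi\rangle=\int_0^t\int_\D v\otimes v:\nabla\varphi\,dx\,ds
\qquad\text{for all $t\geq0$, $\varphi\in\V$.}
\end{equation}
Solutions on $[0,T]$ are defined in the same way.

A weak solution is \emph{admissible}, or satisfies the \emph{weak energy
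inequality}, if $\|v(t)\|\leq\|v^0\|$ for every $t$. It satisfies the
\emph{strong energy inequality} if $\|v(t)\|\leq\|v(s)\|$ for all $0\leq s<t$.
The \emph{local energy inequality} of Duchon and Robert \cite{DR} requires that
the distribution
\begin{equation}\label{e:D}
D[v]:=-\partial_t\frac{|v|^2}{2}-\dv\Bigl(\Bigl(\frac{|v|^2}{2}+p\Bigr)v\Bigr)
\end{equation}
be nonnegative, and the \emph{local energy equality} that it vanish. Since
\eqref{e:D} is cubic, its natural domain of definition is
\[
\U(v):=\text{the largest open subset of $\D\times\,]0,\infty[$ in which }
v\in L^3_{loc}.
\]

De Lellis and Sz\'ekelyhidi \cite{DS2}, building on \cite{DS1}, proved that
these criteria do not restore uniqueness. They found bounded, compactly
supported data on $\R^n$ with infinitely many solutions that conserve the energy
both globally and locally. For the same data they found solutions that
dissipate, and admissible solutions that violate the strong energy inequality.
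They asked which data are ``wild'' in this sense, and whether such data are
dense in $H$.

For the weak energy inequality, density was proved by Sz\'ekelyhidi and
Wiedemann \cite{SW}; see \cite{DRS} for H\"older solutions and \cite{CZZ} for
large classes of rough wild data. For the local energy inequality, density was
obtained by Isett \cite{Isett} on $\T^3$ for short times, and by Gebhard and
Kolumb\'an \cite{GK} on $\T^2$. More regular locally dissipative solutions are
constructed in \cite{DK,GKN}. In all these results the datum is either produced
by the construction or subject to structural assumptions.

For arbitrary data, weak solutions on $\T^n$ were constructed by Wiedemann
\cite{W}, at the price of an initial jump of the energy. Very recently Demmel
and Wiedemann \cite{DW} removed the jump: every $v^0\in H$ on $\T^n$ has an
admissible solution. They leave open whether the strong energy inequality or the
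local energy inequality can be achieved \cite[Section 1.4]{DW}. Our main result
addresses both questions.

\begin{theorem}\label{t:main}
For every $v^0\in H$ there is a global weak solution of \eqref{e:euler} which
satisfies the strong energy inequality and the local energy inequality
$D[v]\geq0$ in $\U(v)$. More precisely, there is $T_1\in[0,\infty]$ such that:
\begin{itemize}
\item[(i)] all weak solutions satisfying the strong energy inequality coincide
up to time $T_1$;
\item[(ii)] if $T_1<\infty$, then infinitely many of them, pairwise distinct at
every time $t>T_1$, satisfy $D[v]\geq0$ in $\U(v)$, have constant energy on
$[T_1,\infty[$, and are locally bounded with $D[v]=0$ in
$\D\times\,]T_1,\infty[$.
\end{itemize}
\end{theorem}

Thus our solution is locally bounded at all times at which there is any choice.
One would like to add that $v\in L^3_{loc}$ everywhere, but this is false.

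\begin{theorem}\label{t:noL3}
Let $\D=\T^n$, or let $\D=\R^n$ with $n=3$ or $n$ even. There is a compactly
supported $v^0\in H$, belonging to $L^q$ for every $q<3$, which has exactly one
admissible solution, and this solution is not in $L^3_{loc}(\D\times I)$ for any
open time interval $I$.
\end{theorem}

Theorem \ref{t:main} is deduced from the following alternative for admissible
solutions. Throughout, $E_0:=\frac12\|v^0\|^2$.

\begin{theorem}\label{t:alt}
For every $v^0\in H$ there is a time $T^*=T^*(v^0)\in[0,\infty]$ with the
following properties.
\begin{itemize}
\item[(i)] Admissible solutions exist and they all coincide up to time $T^*$. On
$[0,T^*[$ they are strongly continuous in $L^2$ and have energy $E_0$. Moreover
$D[v]=0$ in $\U(v)\cap\{t<T^*\}$.
\item[(ii)] If $T^*<\infty$, there is a continuous nonincreasing function
$\uE<E_0$ on $]T^*,\infty[$ for which the following holds. Let $E(t)$ and
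$\mu(x,t)$ be smooth for $t>T^*$, with $\uE<E\leq E_0$ and
$\int_\D\mu\,dx=-E'$. Then there are infinitely many admissible solutions,
pairwise distinct at every time $t>T^*$, which for $t>T^*$ are locally bounded,
strongly continuous in $L^2$, and satisfy
\[
\tfrac12\|v(t)\|^2=E(t),\qquad D[v]=\mu .
\]
\end{itemize}
\end{theorem}

With $E\equiv E_0$ and $\mu=0$ we see that every datum has an admissible solution
which conserves the energy, globally and locally in $\U(v)$, with the possible
exception of a single time. We also obtain the exact range of data for which the
conclusions of \cite[Theorem 1.1]{DS2} hold from the initial time on.

\begin{corollary}\label{c:wild}
For $v^0\in H$ the following are equivalent.
\begin{itemize}
\item[(1)] For every $\eps>0$ there are two admissible solutions which differ on
$[0,\eps]$.
\item[(2)] For every $\eps>0$ some admissible solution violates the energy
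equality on $[0,\eps]$, or the local energy equality in $\U(v)\cap\{t<\eps\}$.
\item[(3)] There are global weak solutions, locally bounded for $t>0$, of each of
the following kinds:
\begin{itemize}
\item[(a)] infinitely many, pairwise distinct at every $t>0$, which have energy
$E_0$ at all times and satisfy the local energy equality;
\item[(b)] solutions with strictly decreasing energy which satisfy the local
energy inequality;
\item[(c)] admissible solutions which violate the strong energy inequality.
\end{itemize}
\end{itemize}
The data with these properties are dense in $H$.
\end{corollary}

\begin{remark}
Three points remain open. First, our local bounds may degenerate as
$t\downarrow T_1$ (and, on $\R^n$, as $|x|\to\infty$), so we do not claim that
$\U(v)$ meets the slice $\{t=T_1\}$. Second, we cannot exclude that the energy
drops at $t=T^*$, which is why two times appear above. One has $T_1\geq T^*$,
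with equality if there is no such drop. Third, we do not know whether the datum
in Theorem \ref{t:noL3} can be bounded or smooth.
\end{remark}

Several ingredients come from earlier work. Restarting a subsolution once it has
lost kinetic energy, averaging, and mollifying at a time--dependent scale is the
method of \cite{DW}. That paper also states, without proof, that its result
extends to $\R^n$ and that nonuniqueness is equivalent to the existence of a
subsolution with an energy deficit. Treating the energy flux as an additional
unknown, which the relaxation does not constrain, goes back to \cite{GK} for
$n=2$; see \cite{Mark,BM} for the compressible case.

The main new point is the last assertion of Theorem \ref{t:alt}(i). Before $T^*$
there is no room for convex integration, and the solution may be far too rough
for Onsager--type criteria such as those of \cite{CET,DR}. We derive the local
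energy equality from uniqueness alone. To this end we approximate the solution
by a damped equation, and use the energy already dissipated to pay for the
damping.

Section 2 collects facts on the pressure and on subsolutions. In Section 3 we
define $T^*$ and state two criteria, Propositions \ref{p:wild} and
\ref{p:rigid}, which are proved in Sections 4 and 5 respectively. Section 6
contains the example of Theorem \ref{t:noL3}, and Section 7 the proofs of the
remaining statements. An auxiliary parabolic equation is solved in the Appendix.

\section{Local energy inequalities and subsolutions}

We denote by $\Sym$ the symmetric $n\times n$ matrices, with the Euclidean norm,
by $I_n$ the identity matrix, by $\nabla^s$ the symmetric gradient and by $P$ the
orthogonal projection onto $H$. We fix an integer $K>n/2+1$ and use
$\|u\|_{H^K}=\|(1-\Delta)^{K/2}u\|$.

\subsection{The pressure}
Fix $1<q<2n/(2n-1)$. Finite measures embed in the Bessel potential space
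$W^{-1/2,q}(\D)$. Hence, for a finite $\Sym$--valued measure $M$,
\[
p[M]:=(-\Delta)^{-1}\dv\dv M
\]
is well defined in $W^{-1/2,q}$. If $f\in H$ and
$\langle f,\varphi\rangle=\int\nabla\varphi:dM$ for all $\varphi\in\V$, then
\begin{equation}\label{e:derham}
f+\dv M+\nabla p[M]=0 .
\end{equation}
Indeed, the left hand side is divergence--free and annihilates $\V$, so it is
harmonic. On $\R^n$ it belongs to $L^2+W^{-3/2,q}$ and on $\T^n$ it has zero
mean, so it vanishes. In particular the pressure of a weak solution is
$p[v\otimes v]$, up to a function of time which does not affect \eqref{e:D}.

For a small ball $B$, splitting $M$ into its parts inside and outside $2B$ and
using the Calder\'on--Zygmund inequality gives
\begin{equation}\label{e:CZ}
\|p[M]\|_{L^{3/2}(B)}\leq C\|M\|_{L^{3/2}(2B)}+C_B\|M\|_{L^1(\D)} .
\end{equation}
Therefore $p\in L^{3/2}_{loc}(\U(v))$, and $D[v]$ is a distribution in $\U(v)$.

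\subsection{Gluing local energy inequalities}\label{s:glue}
We call a weak solution \emph{locally dissipative on $[a,b]$} if
\begin{equation}\label{e:locdis}
\Bigl[\int_\D\frac{|v|^2}{2}\phi\,dx\Bigr]_{t_1}^{t_2}\leq
\int_{t_1}^{t_2}\int_\D\frac{|v|^2}{2}\partial_t\phi
+\Bigl(\frac{|v|^2}{2}+p\Bigr)v\cdot\nabla\phi\,dx\,dt
\end{equation}
whenever $a\leq t_1<t_2\leq b$, $0\leq\phi\in C_c^\infty(\D\times\R)$, and
$v\in L^3(V\cap\{t_1<t<t_2\})$ for some neighborhood $V$ of $\supp\phi$. The
integrand on the right is then summable by \eqref{e:CZ}. We shall use the
following facts.
\begin{itemize}
\item[(L1)] If $v\in C([a,b];H)$ and $D[v]=0$ in $\U(v)\cap\{a<t<b\}$, then $v$
is locally dissipative on $[a,b]$. (Multiply $\phi$ by cutoffs converging to the
indicator function of $]t_1,t_2[$.)
\item[(L2)] If $v$ is locally dissipative on $[a,b]$ and on $[b,c]$, it is so on
$[a,c]$.
\item[(L3)] If $v\in C([a,b];H_w)$ is locally dissipative on $[a,b']$ for every
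$b'<b$, it is so on $[a,b]$. (The functional $\int|v|^2\phi\,dx$ is weakly lower
semicontinuous.)
\item[(L4)] If $v$ is locally dissipative on every $[0,T]$, then $D[v]\geq0$ in
$\U(v)$.
\end{itemize}

\subsection{Subsolutions}
The next notion retains the first two moments of a measure--valued solution
\cite{DM}; compare \cite{SW} and \cite[Definition 2]{DW}.

\begin{definition}
A \emph{subsolution} on $[0,T]$ or $[0,\infty[$ is a pair $(v,M)$, where $v$ is
continuous with values in $H_w$ and $(M_t)$ is a bounded, weakly$^*$ measurable
family of finite $\Sym$--valued measures on $\D$, such that
$M_t\geq v(t)\otimes v(t)$ for a.e.~$t$ and
\[
\langle v(t)-v(0),\varphi\rangle=\int_0^t\int_\D\nabla\varphi:dM_s\,ds
\qquad\text{for all $t$ and all $\varphi\in\V$.}
\]
Its \emph{energy} is $\E(t)=\frac12\tr M_t(\D)$. We denote by $\A(v^0)$ the set
of subsolutions on $[0,\infty[$ with $v(0)=v^0$ and $\E\leq E_0$ a.e.
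\end{definition}

If $v$ is an admissible solution, then $(v,v\otimes v)\in\A(v^0)$. By weak
continuity, every element of $\A(v^0)$ satisfies $\|v(t)\|\leq\|v^0\|$ for all
$t$. By Jensen's inequality, $\A(v^0)$ is closed under finite and countable
convex combinations. Two subsolutions can be concatenated whenever the final
velocity of the first is the initial velocity of the second.

\begin{lemma}\label{l:compact}
Let $(u_k,M_k)$ satisfy the definition of a subsolution on $[0,T]$, with
$u_k(0)=v^0$ and energy at most $E_0+\eps_k$, except that the equation contains
an additional term $\int_0^t\langle f_k,\varphi\rangle\,ds$. Assume that
$\eps_k\to0$ and $f_k\to0$ in $L^2(0,T;H^{-K})$. Then a subsequence of $u_k$
converges in $C([0,T];H_w)$ to the velocity of a subsolution with $\E\leq E_0$.

Moreover $\A(v^0)\neq\emptyset$, and every subsolution on $[0,T]$ with
$v(0)=v^0$ and $\E\leq E_0$ extends to an element of $\A(v^0)$.
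\end{lemma}

\begin{proof}
The $u_k$ are uniformly bounded in $H$, and the functions
$\langle u_k,\varphi\rangle$ are equicontinuous for each $\varphi\in\V$. Thus a
subsequence converges in $C([0,T];H_w)$ to some $v$, while $M_k$ converges
weakly$^*$ to some $M$ in the dual of $L^1(0,T;C_0(\D))$. The equation and the
energy bound pass to the limit. So does the inequality
$M_k\geq u_k\otimes u_k$, because $\iint\phi\,(\xi\cdot u)^2$ is weakly lower
semicontinuous in $u$ for $\phi\geq0$ and $\xi\in\R^n$.

Let now $u$ be the solution of Lemma \ref{l:parabolic} on $[0,1]$, with
$\kappa=0$ and datum $v^0$. Take $M=u\otimes u$ and $f=-\eps(1-\Delta)^Ku$. By
\eqref{e:energyid} the norm of $f$ in $L^2H^{-K}$ is at most $\sqrt{\eps E_0}$.
Letting $\eps\to0$ we get a subsolution on $[0,1]$ with $\E\leq E_0$. Both
remaining claims follow by repeated concatenation.
\end{proof}

\section{The branching time and two criteria}

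\begin{definition}
The \emph{branching time} of $v^0\in H$ is
\[
T^*(v^0):=\inf\bigl\{t\geq0:\ \|v(t)\|<\|v^0\|
\text{ for some }(v,M)\in\A(v^0)\bigr\},
\]
with $\inf\emptyset=\infty$.
\end{definition}

\begin{lemma}\label{l:branch}
\begin{itemize}
\item[(i)] The velocities of all elements of $\A(v^0)$ coincide up to time
$T^*$. Their common value $\bar v$ is a weak solution up to that time, with
$\bar v\in C([0,T^*[;H)$ and $\|\bar v(t)\|=\|v^0\|$ for $t<T^*$.
\item[(ii)] If $T^*<\infty$, there are $(v,M)\in\A(v^0)$ and a continuous
nonincreasing function $\uE$ on $[0,\infty[$ such that $\E\leq\uE$ a.e.~and
$\uE(t)<E_0$ for all $t>T^*$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) For $t<T^*$ the convex set $\{v(t):(v,M)\in\A(v^0)\}$ lies on a sphere of
$H$, so it is a single point. Weak continuity extends this to $t=T^*$. For
a.e.~$t<T^*$ the nonnegative measure $M_t-v\otimes v$ has trace of total mass
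$2\E(t)-2E_0\leq0$, so it vanishes. Weak continuity and constancy of the norm
give strong continuity.

(ii) Choose $t_k\geq T^*$ with $t_k\to T^*$, and $(v_k,M_k)\in\A(v^0)$ with
$g_k:=E_0-\frac12\|v_k(t_k)\|^2>0$. For $t>t_k$ replace $(v_k,M_k)$ by a time
translate of an element of $\A(v_k(t_k))$. The result is still in $\A(v^0)$, and
its energy is at most $E_0-g_k$ after $t_k$. Then
\[
(v,M)=\sum_{k\geq1}2^{-k}(v_k,M_k),\qquad
\uE(t)=E_0-\sum_{k\geq1}2^{-k}g_k\min\{(t-t_k)_+,1\}
\]
have the required properties.
\end{proof}

The first criterion turns any room in the total energy into solutions with a
prescribed local energy balance.

\begin{proposition}\label{p:wild}
Let $(v,M)$ be a subsolution on $[0,\infty[$ with $\E\leq\uE$ a.e., where $\uE$
is continuous and nonincreasing on $[0,\infty[$. Let $E(t)$ and $\mu(x,t)$ be
smooth for $t>0$, with $E$ bounded, $E>\uE$ and $\int_\D\mu\,dx=-E'$. Then there
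are infinitely many weak solutions $u$ with datum $v(0)$, pairwise distinct at
every $t>0$, such that
\begin{gather*}
u\in C(]0,\infty[;H)\cap L^\infty_{loc}(\D\times\,]0,\infty[),\\
\tfrac12\|u(t)\|^2=E(t)\ \text{ for every }t>0,\qquad D[u]=\mu .
\end{gather*}
\end{proposition}

The second criterion applies when there is no room at all.

\begin{proposition}\label{p:rigid}
The solution $\bar v$ of Lemma \ref{l:branch} satisfies $D[\bar v]=0$ in
$\U(\bar v)\cap\{t<T^*\}$.
\end{proposition}

\section{Proof of Proposition \ref{p:wild}}

Set $J=\,]0,\infty[$ and $\Omega=\D\times J$. We shall work with fields
$z=(v,M,m)$, taking values in $\mathcal Z:=\R^n\times\Sym\times\R^n$, which solve
\begin{equation}\label{e:LS}
\begin{gathered}
\dv v=0,\qquad \partial_tv+\dv M+\nabla p=0,\\
\partial_t\tfrac12\tr M+\dv(m+pv)=-\mu .
\end{gathered}
\end{equation}
Put
\[
Z(a):=\bigl(a,\ a\otimes a,\ \tfrac12|a|^2a\bigr)\qquad\text{for }a\in\R^n .
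\]
If $z=Z(v)$ a.e., then \eqref{e:LS} says that $v$ solves the Euler equations with
$D[v]=\mu$. In \ref{s:smooth} we produce a smooth solution of \eqref{e:LS}, whose
pressure is never changed afterwards. The tools of \ref{s:geom} and
\ref{s:waves} are combined in \ref{s:pert} into a perturbation property, which is
iterated in \ref{s:iter}.

\subsection{A smooth subsolution}\label{s:smooth}

\begin{lemma}\label{l:smooth}
Under the assumptions of Proposition \ref{p:wild} there is a smooth solution
$z_*=(v_*,M_*,m_*)$, $p$ of \eqref{e:LS} in $\Omega$ such that
\[
M_*>v_*\otimes v_*,\qquad\int_\D\tr M_*\,dx=2E(t),\qquad v_*\in C(J;H),
\]
and $v_*(t)\rightharpoonup v(0)$ as $t\downarrow0$.
\end{lemma}

\begin{proof}
{\bf Step 1. Mollification in time.} Choose $\tau\in C^\infty(J)$ with
$\tau(0+)=0$, $0<\tau'\leq1$ and $(1+\tau')\uE<E$. Take
$0\leq\zeta\in C_c^\infty(]0,1[)$ with integral $1$ and define
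\begin{align*}
v_1(t)&=\int v(t+s\tau(t))\,\zeta(s)\,ds,\\
M_1(t)&=\int(1+s\tau'(t))\,M_{t+s\tau(t)}\,\zeta(s)\,ds .
\end{align*}
The change of variables $t'=t+s\tau(t)$ shows that $v_1$ and $M_1$ are smooth in
$t\in J$, for the $L^2$ norm and the total variation norm respectively. Hence
$p_1:=p[M_1]\in C^\infty(J;W^{-1/2,q})$. By the chain rule and \eqref{e:derham},
\[
\partial_tv_1+\dv M_1+\nabla p_1=0 .
\]
Since $s\tau'\geq0$, Jensen's inequality gives $R_1:=M_1-v_1\otimes v_1\geq0$.
Since $\uE$ is nonincreasing,
\begin{equation}\label{e:room}
\tfrac12\tr M_1(t)(\D)\leq(1+\tau'(t))\uE(t)<E(t).
\end{equation}
Finally $v_1(t)\rightharpoonup v(0)$ as $t\downarrow0$.

\medskip

{\bf Step 2. Mollification in space.} Errors must be small in $L^1$ also on
$\R^n$, so we let the scale vary from place to place, in the manner of Meyers and
Serrin \cite{MS}. Let $\rho\geq0$ be a radial mollifier supported in the unit
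ball, and $\rho_\ell=\ell^{-n}\rho(\cdot/\ell)$. If $\Gamma$ is the fundamental
solution of $\Delta$, then $\omega_\ell:=\Gamma*\rho_\ell-\Gamma$ is supported in
$\overline B_\ell$ and $\Delta\omega_\ell=\rho_\ell-\delta_0$. The symbol of
$\nabla\omega_\ell$ is $i\xi(1-\hat\rho(\ell\xi))/|\xi|^2$, so Mikhlin's
multiplier theorem gives, for $\ell\leq1$,
\begin{equation}\label{e:mikhlin}
\|f*\nabla\omega_\ell\|\leq C\ell\|f\|,\qquad
\|f*\nabla\omega_\ell\|_{L^q}\leq C\ell^{1/2}\|f\|_{W^{-1/2,q}} .
\end{equation}

Let $\{\chi_\alpha\}_{\alpha\geq1}$ be a locally finite smooth partition of unity
on $\Omega$ with compact supports, and let $\ell_\alpha\in\,]0,1[$ be scales to be
chosen. With all convolutions taken in $x$, define
\begin{gather*}
f^\sharp=\sum_\alpha(\chi_\alpha f)*\rho_{\ell_\alpha},\qquad
\psi=\sum_\alpha f_\alpha*\omega_{\ell_\alpha},\qquad
\Psi=\sum_\alpha g_\alpha*\omega_{\ell_\alpha},\\
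f_\alpha=v_1\cdot\nabla\chi_\alpha,\qquad
g_\alpha=v_1\partial_t\chi_\alpha+(M_1+p_1I_n)\nabla\chi_\alpha .
\end{gather*}
All sums are locally finite. Since $\sum f_\alpha=0$ and $\sum g_\alpha=0$,
\[
\dv v_1^\sharp=\Delta\psi,\qquad
\partial_tv_1^\sharp+\dv M_1^\sharp+\nabla p_1^\sharp=\Delta\Psi .
\]
The left hand sides are smooth in $\Omega$, and $\psi,\Psi$ are smooth in $t$
with values in $W^{-1/2,q}_{loc}$. By interior elliptic estimates $\psi$ and
$\Psi$ are smooth in $\Omega$. As $\Delta\Psi=\dv(2\nabla^s\Psi)-\nabla\dv\Psi$,
the smooth fields
\[
v_*=v_1^\sharp-\nabla\psi,\qquad M_2=M_1^\sharp-2\nabla^s\Psi,\qquad
p_2=p_1^\sharp+\partial_t\psi+\dv\Psi
\]
solve the first two equations in \eqref{e:LS}. Moreover
\[
M_2-v_*\otimes v_*=R_1^\sharp+S,\qquad
S:=(v_1\otimes v_1)^\sharp-v_*\otimes v_*-2\nabla^s\Psi .
\]
Here $R_1^\sharp\geq0$ and $\int\tr R_1^\sharp\,dx=\tr R_1(\D)$.

Let $\eta:J\to\,]0,1]$ be smooth with $\eta(0+)=0$. For fixed $\alpha$, the
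quantities
\begin{gather*}
\|(\chi_\alpha v_1)*\rho_{\ell_\alpha}-\chi_\alpha v_1\|,\qquad
\|(\chi_\alpha v_1\otimes v_1)*\rho_{\ell_\alpha}
-\chi_\alpha v_1\otimes v_1\|_{L^1},\\
\|f_\alpha*\nabla\omega_{\ell_\alpha}\|,\qquad
\|g_\alpha*\nabla\omega_{\ell_\alpha}\|_{L^1}
\end{gather*}
vanish outside a compact subset of $J$. They tend to $0$ with $\ell_\alpha$,
uniformly in $t$. For the first two this follows from $v_1\in C(J;L^2)$, and for
the last two from \eqref{e:mikhlin} and the compactness of the supports. Choose
$\ell_\alpha$ so that all four are at most $2^{-\alpha}\eta(t)$. Then
$v_*\in C(J;H)$, $S\in C(J;L^1)$ and
\[
\|v_*-v_1\|+\|S\|_{L^1}
+\Bigl|\int\tr M_2\,dx-\tr M_1(\D)\Bigr|\leq C\eta(t),
\]
with $C$ depending only on $n$ and $\uE(0)$. In particular
$v_*(t)\rightharpoonup v(0)$ as $t\downarrow0$.

\medskip

{\bf Step 3. Energy and flux.} Let $\gamma$ be a smooth positive probability
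density on $\D$ and $\pi_0=(|S|^2+\eta^2\gamma^2)^{1/2}$. Then $\pi_0$ is smooth
and $M_2+\pi_0I_n>v_*\otimes v_*$. The function
\[
c(t):=E(t)-\frac12\int_\D\tr(M_2+\pi_0I_n)\,dx
\]
is continuous. By \eqref{e:room} it is positive, provided $\eta$ was chosen small
enough.

We need a smooth $\pi_1\geq0$ with $\frac n2\int\pi_1\,dx=c(t)$. On $\T^n$ the
function $c$ is smooth and we take $\pi_1=2c/n$. On $\R^n$ we write
$c=\sum_jc_j$, choosing inductively $c_j\in C^\infty(J)$ between $\frac12$ and
$\frac34$ of $c-\sum_{i<j}c_i$, and we take
$\pi_1=\frac2n\sum_jc_j(t)\rho(x-je_1)$. Set
\[
M_*=M_2+(\pi_0+\pi_1)I_n,\qquad p=p_2-\pi_0-\pi_1 .
\]
It remains to find a smooth $m_*$ with
$\dv(m_*+pv_*)=-\mu-\partial_t\frac12\tr M_*$. On $\T^n$ this is possible because
the right hand side has integral $E'-E'=0$. On $\R^n$ it suffices to integrate in
$x_1$.
\end{proof}

\subsection{The convex hull}\label{s:geom}
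For $r>0$ let $U_r$ be the interior of the convex hull of $\{Z(a):|a|<r\}$. For
$z=(v,M,m)\in\mathcal Z$ set $\delta(z):=\tr M-|v|^2$.

\begin{lemma}\label{l:geom}
There are dimensional constants $C,c_0>0$ such that the following holds.
\begin{itemize}
\item[(i)] The set $\{(z,r):z\in U_r\}$ is open. If $M>v\otimes v$, then
$z\in U_r$ for some $r$.
\item[(ii)] If $z\in U_r$, then $|v|<r$, $\delta(z)>0$ and
$|z-Z(v)|\leq C(1+r)\delta(z)$.
\item[(iii)] If $z\in U_r$, there are $a\neq b$ in $\R^n$, numbers $s_-<0<s_+$
and a smooth $1$--periodic $h:\R\to[s_-,s_+]$ with zero mean such that
\[
z+[s_-,s_+]\bigl(Z(b)-Z(a)\bigr)\subset U_r,\qquad
\sigma:=|b-a|^2\int_0^1h^2\geq c_0\,\delta(z).
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) An interior point of the convex hull of a set is interior to the convex hull
of a finite subset. This gives the openness. It also reduces the second claim to
showing that $z$ is interior to the convex hull of $Z(\R^n)$. If it is not, there
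is a nonconstant affine function
\[
L(v,M,m)=\beta_0+\beta_1\cdot v+B:M+\beta_3\cdot m
\]
with $L(Z(a))\geq0$ for all $a$ and $L(z)\leq0$. Letting $|a|\to\infty$ we find
$\beta_3=0$ and $B\geq0$. Then
$L(z)=L(Z(v))+B:(M-v\otimes v)$ forces $B=0$. Hence $\beta_1=0$ and $L$ is
constant, a contradiction.

(ii) By Carath\'eodory's theorem $z=\sum_i\lambda_iZ(a_i)$, a convex combination
of at most $\dim\mathcal Z+1$ terms with $|a_i|<r$. Thus $|v|<r$ and
\begin{equation}\label{e:variance}
\delta(z)=\sum_i\lambda_i|a_i-v|^2=\sum_{i<j}\lambda_i\lambda_j|a_i-a_j|^2 .
\end{equation}
So $\delta\geq0$ on the open set $U_r$. Since $\delta$ is affine and nonconstant
in $M$, it is positive there. The estimate follows by expanding $Z(a_i)$ around
$v$, since the linear terms cancel and $|D^2Z|\leq C(1+r)$ on the ball of radius
$r$.

(iii) Let $(i,j)$ give the largest term of the last sum in \eqref{e:variance},
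and put $a=a_i$, $b=a_j$. The point $z+s(Z(b)-Z(a))$ lies in the convex hull for
$-\lambda_j\leq s\leq\lambda_i$. As $z$ is an interior point, it lies in $U_r$
for $s$ between $s_-=-\lambda_j/2$ and $s_+=\lambda_i/2$. A periodic function
with zero mean taking only the values $s_\pm$ has mean square
$\lambda_i\lambda_j/4$. Mollifying it, we obtain $h$ with
$\int_0^1h^2\geq\lambda_i\lambda_j/8$.
\end{proof}

\subsection{Localized vortex sheets}\label{s:waves}
Any two velocities $a,b$ can be joined by a flat vortex sheet, which has constant
pressure and conserves energy locally. The next lemma localizes the corresponding
plane waves.

\begin{lemma}\label{l:waves}
Let $a\neq b$, let $\xi$ be a unit vector orthogonal to $b-a$, and let $h$ be
smooth and periodic with zero mean. Let $\chi\in C_c^\infty(\R^n\times\R)$ and
let $p$ be smooth near $\supp\chi$. For every $N\geq1$ there is a smooth field
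$(w,W,f)$ with values in $\mathcal Z$, supported in $\supp\chi$, such that
\begin{equation}\label{e:homog}
\dv w=0,\quad\partial_tw+\dv W=0,\quad
\partial_t\tfrac12\tr W+\dv(f+pw)=0,
\end{equation}
$\int\tr W\,dx=0$ for every $t$, and, uniformly as $N\to\infty$,
\begin{equation}\label{e:approx}
(w,W,f)=\chi\,h\bigl(N\xi\cdot(x-at)\bigr)\bigl(Z(b)-Z(a)\bigr)+O(1/N).
\end{equation}
\end{lemma}

\begin{proof}
For $g\perp\xi$ the matrix $A_g=g\otimes\xi-\xi\otimes g$ is antisymmetric and
$A_g\xi=g$. Write $k=b-a$, $A=A_k$ and $\mathcal L=\partial_t+a\cdot\nabla$. For a
scalar function $\psi$ and a vector $g\perp\xi$ to be chosen, define
\begin{align*}
w&=A\nabla\Delta\psi,\\
W&=a\otimes w+w\otimes a+A\,\nabla^2(\xi\cdot\nabla\psi)\,A^T
-2\nabla^s(A\nabla\mathcal L\psi),\\
Y&=\Delta\psi\,A^Ta+\tfrac12A^TA\,\nabla(\xi\cdot\nabla\psi),\\
f&=-\partial_tY+A_g\nabla\Delta\psi+\Delta\psi\,A\nabla p .
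\end{align*}
By antisymmetry, the fields $w$, $A\nabla\mathcal L\psi$, $A_g\nabla\Delta\psi$
and the third term of $W$ are divergence--free. Hence
$\dv W=a\cdot\nabla w-\mathcal Lw=-\partial_tw$. Furthermore
$\frac12\tr W=\dv Y$ and $\dv(\Delta\psi\,A\nabla p)=-w\cdot\nabla p$. This
proves \eqref{e:homog}, and $\int\tr W\,dx=0$ if $\psi$ has compact support.

Let $h_3$ be periodic with $h_3'''=h$, and take
$\psi=N^{-3}\chi\,h_3(N\xi\cdot(x-at))$. The last term of $f$ is $O(1/N)$, and so
is every term in which a derivative falls on $\chi$. Since $\mathcal L$
annihilates the phase, what remains is $\chi h$ times
\[
\bigl(k,\ a\otimes k+k\otimes a+k\otimes k,\ f_0+g\bigr),\qquad
f_0:=(a\cdot\xi)\,A^T\frac{a+b}{2}.
\]
The first two entries are those of $Z(b)-Z(a)$. As $a\cdot\xi=b\cdot\xi$,
\[
f_0\cdot\xi=(a\cdot\xi)\frac{|b|^2-|a|^2}{2}
=\tfrac12\bigl(|b|^2b-|a|^2a\bigr)\cdot\xi .
\]
Therefore $g:=\frac12(|b|^2b-|a|^2a)-f_0$ is orthogonal to $\xi$, and this choice
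gives \eqref{e:approx}.
\end{proof}

\subsection{The perturbation property}\label{s:pert}
Let $z_*$ and $p$ be as in Lemma \ref{l:smooth}, and write $y=(x,t)$. By Lemma
\ref{l:geom}(i), the monotonicity of $U_r$ in $r$ and a partition of unity, there
is a continuous $r:\Omega\to\,]0,\infty[$ with $z_*(y)\in U_{r(y)}$ for all $y$.

Let $X$ be the set of smooth solutions $z=(v,M,m)$ of \eqref{e:LS} in $\Omega$,
with this pressure $p$, such that
\[
z(y)\in U_{r(y)}\ \text{ for all }y,\qquad
\int_\D\tr M\,dx=2E(t)\ \text{ for all }t .
\]
Then $z_*\in X$. For $z\in X$ we put
\[
I_z(t):=\int_\D\delta(z)\,dx=2E(t)-\|v(t)\|^2>0 .
\]

\begin{proposition}\label{p:pert}
There is a dimensional constant $c\in\,]0,\frac12]$ with the following property.
For every $z\in X$ and every continuous $\eta:J\to\,]0,1]$ there is
$z'=(v',M',m')\in X$ such that, at every time $t\in J$,
\[
I_{z'}\leq(1-c)I_z+2\eta,\qquad\|v'-v\|^2\leq I_z+2\eta,\qquad
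\|v'-v\|_{H^{-1}}\leq\eta .
\]
\end{proposition}

\begin{proof}
{\bf Step 1. The cover.} For $y_0\in\Omega$ apply Lemma \ref{l:geom}(iii) to
$z(y_0)\in U_{r(y_0)}$, and put $\Sigma=[s_-,s_+](Z(b)-Z(a))$. For all $y$ in a
small ball around $y_0$ we have
\begin{equation}\label{e:local}
z(y)+\Sigma\subset U_{r(y)},\qquad\sigma\geq\tfrac12c_0\,\delta(z(y)).
\end{equation}
Since $\Omega$ has covering dimension $n+1$, there is a locally finite smooth
partition of unity $\{\chi_\alpha\}_{\alpha\geq1}$, with compact supports
subordinate to these balls, of which at most $n+2$ members are nonzero at any
point. Denote by $a_\alpha,b_\alpha,h_\alpha,\sigma_\alpha,\Sigma_\alpha$ the
data of a ball containing $\supp\chi_\alpha$. As
$\sum\chi_\alpha^2\geq1/(n+2)$,
\begin{equation}\label{e:gain}
\sum_\alpha\sigma_\alpha\chi_\alpha^2\geq c\,\delta(z),\qquad
c:=\min\Bigl\{\frac{c_0}{2(n+2)},\frac12\Bigr\}.
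\end{equation}
By \eqref{e:local} and convexity, the compact set
\[
\mathcal C(y):=\sum_\alpha\chi_\alpha(y)\bigl(z(y)+\Sigma_\alpha\bigr)
\]
lies in $U_{r(y)}$. It depends continuously on $y$. Hence there is a continuous
$\eps:\Omega\to\,]0,\infty[$ such that the closed $\eps(y)$--neighborhood of
$\mathcal C(y)$ still lies in $U_{r(y)}$. It is this use of convexity that allows
the waves to overlap, so that every time slice is perturbed.

\medskip

{\bf Step 2. The frequencies.} Let $\tilde z_\alpha=(w_\alpha,W_\alpha,f_\alpha)$
be the field of Lemma \ref{l:waves} for $a_\alpha,b_\alpha,h_\alpha,\chi_\alpha$
and frequency $N_\alpha$. Let $e_\alpha$ be the error term in \eqref{e:approx}.
We choose $N_1,N_2,\dots$ successively so large that
$|e_\alpha|\leq2^{-\alpha}\eps$ in $\Omega$ and, for every $t$,
\begin{multline}\label{e:freq}
|\langle w_\alpha,v\rangle|+\sum_{\beta<\alpha}|\langle w_\alpha,w_\beta\rangle|
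+\Bigl|\|w_\alpha\|^2-\sigma_\alpha\int\chi_\alpha^2\,dx\Bigr|\\
+\|w_\alpha\|_{H^{-1}}+\|e_\alpha\|_{L^1}\leq2^{-\alpha}\eta(t).
\end{multline}
This is possible because the left hand side vanishes outside a compact subset of
$J$ and is $O(1/N_\alpha)$ uniformly in $t$. Indeed, $h_\alpha$ and
$h_\alpha^2-\int_0^1h_\alpha^2$ have periodic primitives, so one can integrate by
parts in the spatial direction of oscillation.

\medskip

{\bf Step 3. Conclusion.} Let $z'=z+\sum_\alpha\tilde z_\alpha$. The sum is
locally finite, so $z'$ is a smooth solution of \eqref{e:LS}. Since
$0\in\Sigma_\alpha$, both $z'(y)$ and all the partial sums lie within $\eps(y)$
of $\mathcal C(y)$, and hence in $U_{r(y)}$. Next,
\[
\tr M'=\sum_\alpha\bigl(\chi_\alpha\tr M+\tr W_\alpha\bigr).
\]
By \eqref{e:approx} and \eqref{e:local} each summand is at least
$-\sqrt n\,|e_\alpha|$. In view of \eqref{e:freq} we may integrate term by term,
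which gives $\int\tr M'\,dx=2E$. Thus $z'\in X$, and the same holds for the
partial sums.

The velocities of the partial sums have squared norm at most $2E$. By
\eqref{e:freq} this gives $\sum\|w_\alpha\|^2\leq I_z+2\eta$. Using
\eqref{e:freq} again, $w=\sum w_\alpha$ converges in $L^2$ at every time, with
$|\langle w,v\rangle|\leq\eta$ and $\|w\|_{H^{-1}}\leq\eta$. Expanding the square
and using \eqref{e:gain},
\[
\|v'\|^2\geq\|v\|^2+\sum_\alpha\sigma_\alpha\int\chi_\alpha^2\,dx-2\eta
\geq\|v\|^2+cI_z-2\eta .
\]
Finally $\|w\|^2=\|v'\|^2-\|v\|^2-2\langle w,v\rangle\leq I_z+2\eta$.
\end{proof}

\subsection{Iteration}\label{s:iter}
Fix a continuous $\eta:J\to\,]0,1]$ with $\eta(0+)=0$. Set $z^{(0)}=z_*$ and
obtain $z^{(k+1)}$ from $z^{(k)}$ by Proposition \ref{p:pert}, applied with
$2^{-k-1}\eta$. Since $E$ is bounded,
\[
\sup_tI_{z^{(k)}}(t)\leq C(1+k)(1-c)^k .
\]
Hence the velocities $v^{(k)}$ converge in $H$, uniformly in $t\in J$, to a field
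$u$ with
\[
\|u(t)\|^2=2E(t),\qquad\|u(t)-v_*(t)\|_{H^{-1}}\leq\eta(t)
\qquad\text{for every }t>0 .
\]
Each $v^{(k)}$ is smooth and bounded in $L^2$, and so weakly continuous in $t$.
The same is then true of $u$, and $u\in C(J;H)$ because its norm is continuous.
Moreover $u(t)$ converges weakly to the datum of the given subsolution as
$t\downarrow0$.

By Lemma \ref{l:geom}(ii) we have $|u|\leq r$ a.e.~and $z^{(k)}\to Z(u)$ in
$L^1_{loc}(\Omega)$. So $Z(u)$ solves \eqref{e:LS}, which means that $u$ is a
weak solution with $D[u]=\mu$.

To get infinitely many solutions, note that $\|u(t)\|>\|v_*(t)\|$. Therefore
$\|u(t)-v_*(t)\|_{H^{-1}}$ is a positive continuous function on $J$. Repeat the
construction with $\eta$ replaced by half of this function, and continue
inductively. At each $t>0$ the resulting solutions have strictly decreasing
$H^{-1}$ distances from $v_*(t)$, so they are pairwise distinct. \qed

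\section{Proof of Proposition \ref{p:rigid}}

Fix $0<T<T^*$ and write $v=\bar v$. Thus $v\in C([0,T];H)$ and
$\frac12\|v(t)\|^2=E_0$. We shall approximate $v$, strongly in
$L^3_{loc}(\U(v))$, by fields which almost satisfy the local energy equality. The
letter $C$ denotes constants independent of the parameter $\eps\in\,]0,1[$.

\medskip

{\bf Step 1. A damped equation.} Let $Q=\mathrm{Id}-e^{\Delta}$, where
$e^{s\Delta}$ is the heat semigroup on $\D$. For a field $u$ put
\[
\Phi=\bigl(|Qu|-2|Qv|\bigr)_+Qu,\qquad
\Theta=\bigl(|Qu|-2|Qv|\bigr)_+|Qu|^2 .
\]
With a dimensional constant $\kappa>0$ to be fixed below, consider
\begin{equation}\label{e:damped}
\partial_tu+P\dv(u\otimes u)+\eps(1-\Delta)^Ku+\kappa PQ\Phi=0 .
\end{equation}
By Lemma \ref{l:parabolic} this equation can be solved up to time $T$, from any
initial time and any datum in $H$. We monitor the \emph{gap} and the distance
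from $v$,
\[
G(t):=E_0+\eps-\tfrac12\|u(t)\|^2,\qquad F(t):=\tfrac12\|u(t)-v(t)\|^2 .
\]
Along solutions of \eqref{e:damped} both are continuous, and
\begin{equation}\label{e:Gprime}
G'=\eps\|u\|_{H^K}^2+\kappa\int_\D\Theta\,dx\geq0 .
\end{equation}

The damping can be written as a stress. Since
$Q=-\int_0^1\Delta e^{s\Delta}ds$, for $\varphi\in\V$ we have
\[
\langle Q\Phi,\varphi\rangle=\int_\D S:\nabla\varphi\,dx,\qquad
S:=2\int_0^1\nabla^s\bigl(e^{s\Delta}\Phi\bigr)\,ds .
\]
Where $\Phi\neq0$ we have $|Qu|\leq2|Q(u-v)|$, so that $|\Phi|\leq4|Q(u-v)|^2$.
The operator $\nabla e^{s\Delta}$ has norm at most $Cs^{-1/2}$ on $L^1$. Hence
$\|S\|_{L^1}\leq C_1F$, with $C_1$ dimensional. Define
\[
M:=u\otimes u+\kappa\bigl(|S|I_n-S\bigr)\geq u\otimes u,\qquad
\kappa:=\frac{1}{8nC_1}.
\]
Then, for every $\varphi\in\V$,
\begin{equation}\label{e:Mweak}
\frac{d}{dt}\langle u,\varphi\rangle=\int_\D M:\nabla\varphi\,dx
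-\eps\langle(1-\Delta)^Ku,\varphi\rangle ,
\end{equation}
and, \emph{as long as $F\leq8G$},
\begin{equation}\label{e:budget}
\frac12\int_\D\tr M\,dx\leq\frac12\|u\|^2+n\kappa C_1F
\leq\frac12\|u\|^2+G=E_0+\eps .
\end{equation}

\medskip

{\bf Step 2. Enforcing $F\leq8G$.} Start with $u(0)=v^0$, so that $F(0)=0$ and
$G(0)=\eps$. Solve \eqref{e:damped} until the first time $t_1<T$ at which $F=8G$,
if there is one. At that time restart from the midpoint
\[
u(t_1+):=\tfrac12\bigl(u(t_1-)+v(t_1)\bigr),
\]
and continue in the same way. By the parallelogram law, at each restart
\begin{equation}\label{e:jump}
G(t_j+)=\frac{\eps+G(t_j-)}{2}+\frac{F(t_j-)}{4}\geq\frac52G(t_j-),\qquad
F(t_j+)=2G(t_j-).
\end{equation}
In particular $F<8G$ right after the restart. Since $\eps\leq G\leq E_0+\eps$,
there are only finitely many restarts $t_1<\dots<t_L$, and the process reaches
time $T$. The function $G$ is nondecreasing and $F\leq8G$ on all of $[0,T]$.

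The $j$-th jump of $u$ has norm $2G(t_j-)^{1/2}$, and by \eqref{e:jump} these
numbers grow geometrically. Together with \eqref{e:Gprime} this gives
\begin{gather}
\sum_j\|u(t_j+)-u(t_j-)\|+\sup_t\|u(t)-v(t)\|\leq C\,G(T)^{1/2},\label{e:small1}\\
\eps\int_0^T\|u\|_{H^K}^2\,dt+\kappa\int_0^T\int_\D\Theta\,dx\,dt\leq G(T).
\label{e:small2}
\end{gather}

\medskip

{\bf Step 3. The gap tends to zero.} We claim that $G(T)\to0$ as $\eps\to0$. The
field $u$ is not an approximate subsolution, because it jumps. However, the jumps
can be removed by changing the past. Set $t_0=0$, $t_{L+1}=T$,
$\lambda(t)=2^{j-L}$ on $]t_j,t_{j+1}[$, and
\[
\tilde u=v+\lambda(u-v),\qquad\tilde M=(1-\lambda)\,v\otimes v+\lambda M .
\]
At each restart $\lambda$ is doubled and $u-v$ is halved. Hence $\tilde u$ is
continuous in time, with $\tilde u(0)=v^0$ and $\tilde u(T)=u(T)$.

Between restarts $(\tilde u,\tilde M)$ is a fixed convex combination of
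$(v,v\otimes v)$ and $(u,M)$. So $\tilde M\geq\tilde u\otimes\tilde u$, and by
\eqref{e:budget} its energy is at most $E_0+\eps$. By \eqref{e:Mweak} it solves
the equation of a subsolution with the error $-\lambda\eps(1-\Delta)^Ku$. By
\eqref{e:small2} the norm of this error in $L^2H^{-K}$ is at most
$\sqrt{\eps(E_0+\eps)}$.

Lemma \ref{l:compact} now applies along any sequence $\eps\to0$, and any limit
extends to an element of $\A(v^0)$. Since $T<T^*$, the limit is $v$. In
particular $u(T)\rightharpoonup v(T)$, so
$\liminf\frac12\|u(T)\|^2\geq E_0$. This proves the claim.

\medskip

{\bf Step 4. Convergence in $L^3$.} If $|Qu|>4|Qv|$, then $|Qu|^3\leq2\Theta$.
Moreover $e^\Delta u$ and $e^\Delta v$ are uniformly bounded. Therefore,
pointwise,
\[
|u|^3\leq C\bigl(1+|v|^3+\Theta\bigr).
\]
By Step 3, \eqref{e:small1} and \eqref{e:small2}, we have $u\to v$ in
$L^\infty_tL^2_x$ and $\Theta\to0$ in $L^1$. Vitali's theorem gives $u\to v$ in
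$L^3_{loc}(\U(v)\cap\{t<T\})$. By \eqref{e:CZ}, $p_u:=p[u\otimes u]$ converges to
$p=p[v\otimes v]$ in $L^{3/2}_{loc}$ of the same set.

\medskip

{\bf Step 5. Conclusion.} Let $\phi\in C_c^\infty(\U(v)\cap\{t<T\})$. Between
restarts we can test \eqref{e:damped} with $\phi u\in L^2H^K$. Summing over the
intervals, we obtain
\begin{align*}
&\int_0^T\int_\D\frac{|u|^2}{2}\partial_t\phi
+\Bigl(\frac{|u|^2}{2}+p_u\Bigr)u\cdot\nabla\phi\,dx\,dt
=-\sum_j\Bigl[\int_\D\frac{|u|^2}{2}\phi\,dx\Bigr]_{t_j-}^{t_j+}\\
&\qquad+\eps\int_0^T\langle(1-\Delta)^Ku,\phi u\rangle\,dt
+\kappa\int_0^T\int_\D\Phi\cdot QP(\phi u)\,dx\,dt .
\end{align*}
By Step 4 the left hand side converges to $D[v]$ applied to $\phi$. The first two
terms on the right are bounded by $CG(T)^{1/2}$ and $CG(T)$, thanks to
\eqref{e:small1} and \eqref{e:small2}. For the last one, note that
$|\Phi|^{3/2}\leq\Theta$, that $QP$ is bounded on $L^3$, and that $\phi u$ stays
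bounded in $L^3$ as $\eps\to0$. So this term is at most $CG(T)^{2/3}$ for small
$\eps$. Hence $D[v]=0$ in $\U(v)\cap\{t<T\}$, and $T<T^*$ was arbitrary. \qed

\section{Initial data without solutions in $L^3$}

We prove Theorem \ref{t:noL3} by approximating the datum extremely fast by smooth
steady flows. The same mechanism underlies generic well--posedness in two
dimensions, see \cite{Galeati}. We call $U\in\V$ \emph{steady} if
$P\dv(U\otimes U)=0$. The following is the classical weak--strong estimate
\cite{Lions}.

\begin{lemma}\label{l:stab}
If $U$ is steady and $v$ is an admissible solution, then
\[
\|v(t)-U\|\leq e^{t\|\nabla U\|_\infty}\|v^0-U\| .
\]
\end{lemma}

\begin{proof}
Let $F(t)=E_0-\langle v(t),U\rangle+\frac12\|U\|^2$. Then
$F\geq\frac12\|v-U\|^2$, with equality at $t=0$. For every $w\in H$ we have
$\langle w,U\cdot\nabla U\rangle=0$ and $\langle U,w\cdot\nabla U\rangle=0$.
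Therefore \eqref{e:weak} gives
\[
F'=-\int_\D(v-U)\otimes(v-U):\nabla U\,dx\leq2\|\nabla U\|_\infty F ,
\]
and we conclude by Gronwall's lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:noL3}]
We need nonzero steady fields with small support. On $\T^n$ we use the shear
flows $f(x_2)e_1$. On $\R^n$ with $n$ even we use translates and dilates of
$f(|x|^2)\mathbb Jx$, where $f\in C_c^\infty(]0,1[)$,
$\mathbb J^T=-\mathbb J$ and $\mathbb J^2=-I_n$. On $\R^3$ we use translates and
dilates of a nontrivial smooth compactly supported steady Euler flow, whose
existence was proved by Gavrilov \cite{Gavrilov}.

In each case we can choose inductively steady fields $W_k$, $k\geq1$, with
pairwise disjoint supports in a fixed compact set and $\|W_k\|_{L^3}=1$, while
$|\supp W_k|\leq2^{-k}$ is as small as we like. The sums $U_k=W_1+\dots+W_k$ are
steady, and $L_k=\|\nabla U_k\|_\infty$ is nondecreasing. Since
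$\|W_k\|\leq|\supp W_k|^{1/6}$, we can arrange that
\[
\|W_{k+1}\|\leq2^{-k-1}e^{-kL_k}.
\]
Let $v^0=\sum_kW_k$. By H\"older's inequality the series converges in $L^q$ for
every $q<3$, whereas $\int|v^0|^3\,dx=\infty$. Being an $L^2$ limit of steady
fields, $v^0$ is a stationary weak solution. If $v$ is any admissible solution
with this datum, Lemma \ref{l:stab} gives, for each $t$,
\[
\|v(t)-U_k\|\leq2^{-k}e^{(t-k)L_k}\to0\qquad\text{as }k\to\infty .
\]
Hence $v(t)=v^0$ for all $t$.
\end{proof}

\section{Proofs of Theorem \ref{t:alt}, Corollary \ref{c:wild} and
Theorem \ref{t:main}}

\subsection{Theorem \ref{t:alt}}
Let $T^*$ be the branching time. Every admissible solution gives an element of
$\A(v^0)$. So Lemma \ref{l:branch}(i) and Proposition \ref{p:rigid} prove all of
(i), except for existence when $T^*<\infty$, which follows from (ii).

For (ii), take the subsolution and the function $\uE$ of Lemma
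\ref{l:branch}(ii), and apply Proposition \ref{p:wild} with initial time $T^*$.
The resulting solutions start from $\bar v(T^*)$. Concatenated with $\bar v$ they
are weak solutions on $[0,\infty[$, and they are admissible because $E\leq E_0$.
\qed

\subsection{Corollary \ref{c:wild}}
By Theorem \ref{t:alt}(i), each of (1), (2) and (3) implies $T^*=0$. Conversely,
assume $T^*=0$. Fix a smooth positive probability density $\gamma$ on $\D$ and
apply Theorem \ref{t:alt}(ii) with $\mu=-E'(t)\gamma(x)$.

The choice $E\equiv E_0$ gives (a), and hence (1). Next take
$E(t)=E_0-\int_0^t\sigma$, with $\sigma$ smooth and
$0<\sigma(s)<e^{-s}(E_0-\uE(s))$. Then $E>\uE$, because $\uE$ is nonincreasing.
This gives (b), and hence (2). For (c), subtract from $E_0$ a small bump function
supported in $]1,2[$.

To prove the density, let $v^0\in H$ and $\beta>0$. Apply Proposition
\ref{p:wild} to any element of $\A(v^0)$, with $\uE\equiv E_0$ and
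$E(t)=E_0+\beta e^{-t}$. The solution $u$ satisfies $u(t)\rightharpoonup v^0$ and
$\|u(t)\|^2\to\|v^0\|^2+2\beta$ as $t\downarrow0$. Thus
$\|u(t_0)-v^0\|^2\leq3\beta$ for small $t_0>0$. The translate $u(t_0+\cdot)$ is
an admissible solution with strictly decreasing energy, so $T^*(u(t_0))=0$. \qed

\subsection{Theorem \ref{t:main}}
Let $\mathcal T$ be the set of $T\geq0$ for which there is a weak solution $v$ on
$[0,T]$ with the following two properties:
\begin{itemize}
\item $v$ satisfies the strong energy inequality and is locally dissipative on
$[0,T]$;
\item for every $T'\leq T$, the restriction of $v$ is the only weak solution on
$[0,T']$ satisfying the strong energy inequality.
\end{itemize}
Then $\mathcal T$ is an interval containing $0$, and the corresponding solutions
are restrictions of one another. Let $T_1=\sup\mathcal T$. Statement (i) holds by
construction and weak continuity. If $T_1=\infty$, the proof is complete by (L4).

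Assume $T_1<\infty$. We first check that $T_1\in\mathcal T$, which is trivial if
$T_1=0$. Otherwise, the functions $\langle v(t),\varphi\rangle$ with
$\varphi\in\V$ are Lipschitz, so $v(t)$ has a weak limit $v(T_1)$ as
$t\uparrow T_1$. The extended solution satisfies the strong energy inequality by
lower semicontinuity of the norm, is locally dissipative by (L3), and is unique
by weak continuity.

Let $v^1=v(T_1)$. We claim that $T^*(v^1)=0$. Otherwise pick
$0<\theta<T^*(v^1)$ and continue $v$ on $[T_1,T_1+\theta]$ by the solution of
Lemma \ref{l:branch}(i) with datum $v^1$. The continuation has constant energy,
and it is locally dissipative by Proposition \ref{p:rigid} and (L1). By (L2), the
extended solution has the first property above.

It also has the second. Indeed, let $T_1<T'\leq T_1+\theta$ and consider any
solution on $[0,T']$ satisfying the strong energy inequality. It agrees with $v$
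up to time $T_1$, and afterwards its energy is at most $\frac12\|v^1\|^2$. By
Lemma \ref{l:compact} its part after $T_1$ extends to an element of $\A(v^1)$, so
it agrees with our continuation. Hence $T_1+\theta\in\mathcal T$, a contradiction.

We can therefore continue $v$ after $T_1$ by any of the solutions of Theorem
\ref{t:alt}(ii) with datum $v^1$, $E\equiv\frac12\|v^1\|^2$ and $\mu=0$. These
have constant norm, so they are strongly continuous on $[T_1,\infty[$. The
resulting global solutions satisfy the strong energy inequality, and $D[v]\geq0$
in $\U(v)$ by (L1), (L2) and (L4). This proves (ii). \qed

\appendix
\section{The damped hyperviscous equation}

\begin{lemma}\label{l:parabolic}
Let $\eps>0$, $\kappa\geq0$, $0\leq g\in C([0,T];L^2(\D))$ and
$Q=\mathrm{Id}-e^\Delta$. For every $t_0\in[0,T[$ and $u_0\in H$ the problem
\[
\partial_tu+P\dv(u\otimes u)+\eps(1-\Delta)^Ku
+\kappa PQ\bigl[(|Qu|-g)_+Qu\bigr]=0,\qquad u(t_0)=u_0,
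\]
has a solution $u\in C([t_0,T];H)\cap L^2(t_0,T;H^K)$ with
$\partial_tu\in L^2(t_0,T;H^{-K})$. It satisfies
\begin{equation}\label{e:energyid}
\frac{d}{dt}\frac12\|u\|^2=-\eps\|u\|_{H^K}^2
-\kappa\int_\D(|Qu|-g)_+|Qu|^2\,dx .
\end{equation}
\end{lemma}

\begin{proof}
Denote by $B(t,u)$ the sum of the two nonlinear terms. We have
$L^1\subset H^{1-K}$, and for $y,y'\in\R^n$
\[
\bigl|(|y|-g)_+y-(|y'|-g)_+y'\bigr|\leq(|y|+|y'|)\,|y-y'| .
\]
Hence $B:[0,T]\times H\to H^{-K}$ is continuous, $B(t,0)=0$, and
\[
\|B(t,u)-B(t,u')\|_{H^{-K}}\leq C(\|u\|+\|u'\|)\,\|u-u'\| .
\]
The solution of the linear equation $\partial_tu+\eps(1-\Delta)^Ku=f$ is
continuous in $L^2$ and satisfies
\[
\|u(t)\|^2+\eps\int_{t_0}^t\|u\|_{H^K}^2\,ds\leq
\|u_0\|^2+\frac1\eps\int_{t_0}^t\|f\|_{H^{-K}}^2\,ds .
\]
The contraction principle in $C([t_0,t_0+\theta];H)$ thus gives a solution in the
stated class, for a time $\theta$ depending only on $n$, $K$, $\eps$, $\kappa$
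and an upper bound for $\|u_0\|$. In this class the equation can be tested with
$u$, which yields \eqref{e:energyid}. So $\|u\|$ does not increase, and the
solution extends up to time $T$.
\end{proof}

\end{document}
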